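\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\hs}[1]{\langle #1\rangle}

\newcounter{item}[section]
\renewcommand{\theitem}{\thesection.\arabic{item}}
\newcommand{\sect}[1]{\par\bigskip\refstepcounter{section}%
  \textbf{\thesection. #1}\par\nobreak}
\newcommand{\num}[1]{\par\medskip\refstepcounter{item}%
  \textbf{\theitem\ \ #1}\ }
\newcommand{\pf}{\par\smallskip\textit{Proof.}\ }
\newcommand{\qed}{\hfill$\square$\par}

\begin{document}

{\footnotesize\noindent Running head: Undecidable families of threefolds
\hfill Claude. Autonomous unpublished manuscript

\noindent Math.\ Subj.\ Class.\ (2020): 03B25, 11U05, 11G05, 14G12\par}

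\vspace{20mm}

\begin{center}
{\Large Inert primitive divisors and\\[1ex]
undecidable families of threefolds}
\end{center}

\bigskip

\begin{quote}
{\small \textbf{Abstract.}
Cornelissen and Zahidi deduced from a conjecture on elliptic divisibility
sequences that no algorithm tells whether every member of a one-parameter
family of hypersurfaces over $\Q$ has a rational point. We prove this
unconditionally, over every number field, for hypersurfaces in affine
$4$-space. Thus the sentences $(\forall\exists\exists\exists\exists)(G=0)$
that are true in $\Q$ form an undecidable set. The best earlier results
known to us need seven quantifiers, or seventeen if at most one of them may
be universal.

In our families every member has points everywhere locally, and the existence
of a rational point on any single member is decidable.

The proof finds inert primitive divisors along a multiplicative grid of
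indices, and uses Ch\^atelet surfaces to read off which of these primes divide
the parameter. One existential quantifier is too few for undecidability. The
cases of two and three remain open.}
\end{quote}

\bigskip

\textbf{Introduction.}

\medskip

How small can an undecidable question about rational points be? A logician
will count quantifiers and a geometer will count dimensions. Both counts apply
to a sentence
$$(\forall t_1\dots t_m)(\exists x_1\dots x_n)\ :\
G(t_1,\dots,t_m,x_1,\dots,x_n)=0,$$
which says that all members of an $m$-parameter family of hypersurfaces in
$\A^n$ have a rational point. We call it a $\forall^m\exists^n$-sentence.

Cornelissen and Zahidi (\cite{CZ}, Theorem 5.3) showed that such sentences are
undecidable over $\Q$ already for $m=1$, provided that a certain elliptic
divisibility sequence has primitive divisors of odd order that are inert in
prescribed quadratic fields. They gave no bound on $n$. Poonen \cite{Po1} then
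proved undecidability without any conjecture, using more universal quantifiers.
Koenigsmann \cite{Ko} found a universal definition of $\Z$ in $\Q$, and also a
$\forall\exists$-definition with one universal quantifier. Daans \cite{Da}
obtained undecidability for the prefix $\forall^9\exists^{10}$.

In 2026, Hilbert's Tenth Problem over $\Q$ (the case $m=0$) was answered
negatively by OpenAI \cite{OAI}, and $\Z$ was shown to be diophantine in $\Q$;
see Bhargava and Burungale \cite{BB}, and \cite{PN} for a definition with ten
unknowns. Sun proved undecidability for $\exists^{27}$ in \cite{Su1}, and later
for $\exists^{17}$ (as reported in \cite{PN}). The shortest undecidable prefix
over $\Q$ that we know of is also due to Sun: it is $\forall^4\exists^3$
(\cite{Su3}, Corollary 1.1).

Our main result (\ref{main}, \ref{cor}) is that \textsl{over every number
field, the set of true $\forall\exists^4$-sentences is undecidable.} In
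geometric terms, \textsl{no algorithm tells whether every member of a
one-parameter family of threefolds has a rational point.} The total number of
quantifiers drops from seven to five, and for one-parameter families the number
of unknowns drops from seventeen to four.

\medskip

The proof does not interpret the ring $\Z$. It stores a whole computation in
the prime factors of the parameter $t$. Let $P$ be a point of infinite order on
an elliptic curve of rank one, and let $p_0,\dots,p_k$ be odd primes with
product $N$. A configuration of a register machine is a vector
$\gamma\in\N^{k+1}$, and we attach to it the index
$n(\gamma)=\prod p_i^{h\gamma_i}$. We show in \ref{zsig} that \textsl{for a
suitable choice of $P$, of $h$ and of a quadratic extension, every index
$Nn(\gamma)$ is the order of $P$ modulo some inert prime $\fq_\gamma$.} This is
an inertial Zsigmondy theorem for a sparse set of indices, and it replaces the
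conjecture of \cite{CZ}. Over $\Q$, a finite set of configurations can now be
recorded as the product $t$ of the corresponding primes.

To read the record we use a bit $b_t(n)$. Roughly, it is the parity of the
number of inert primes dividing $t$ modulo which $nP$ has order $N$. We
construct \textsl{a Ch\^atelet surface, depending algebraically on $t$, $nP$
and $n'P$, that has a rational point exactly when $b_t(n)\neq b_t(n')$}
(\ref{chat}, \ref{bit}). A step of the machine multiplies the index by a fixed
fraction. Hence the statement ``the set recorded by $t$ is not closed under the
steps of the machine'' asks for a point on the elliptic curve together with a
point on a surface, that is, for a point on a threefold. If the machine runs
forever, no finite set containing the initial configuration is closed, and
every $t$ gives a rational point.

\medskip

\textbf{Remarks.} (i) We use neither \cite{OAI} nor the negative answer to
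Hilbert's Tenth Problem over $\Z$. This is why all number fields can be treated
alike. For the existential theory of number fields other than $\Q$, see
\cite{Su2} (quadratic fields) and \cite{PV} (conditional results).

(ii) Several ideas are borrowed. The use of the multiples of a point over $\Q$
follows Pheidas \cite{Ph} and \cite{CZ}. Inert primitive divisors are obtained
from periodicity and quadratic reciprocity in \cite{CZ}, Section 7, for one
curve and certain prime power indices; Proposition \ref{zsig} extends that
technique. The Brauer--Manin obstruction on Ch\^atelet surfaces was used for
diophantine definitions by Poonen \cite{Po2}, and more recently in \cite{Su3}.
Keeping registers in the exponents of primes goes back to Minsky \cite{Mi} and
Conway \cite{Co}.

(iii) We do not determine the least $n$ for which $\forall\exists^n$ is
undecidable. It is $2$, $3$ or $4$; see Section \ref{disc}. Nor do we prove the
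conjecture of \cite{CZ}.

(iv) All the number theory is in Sections \ref{eds} and \ref{par}, which can be
read without any logic.

\sect{Sentences and their complexity.}

\num{Conventions.} Throughout, $K$ is a fixed number field with ring of
integers $\OO$, and $\N=\{0,1,2,\dots\}$. The normalized valuation at a prime
$\fq$ is $v_\fq$. The \textsl{$\forall^m\exists^n$-theory of $K$} is the set of
sentences of the shape displayed in the introduction that are true in $K$,
where $G$ has coefficients in $K$. For $K=\Q$ we may clear denominators. These
are then $\Pi_2^+$-sentences with $m$ universal quantifiers in the sense of
\cite{CZ}.

The following lower bound is well known.

\num{Lemma.}\label{one} \textsl{The $\forall\exists$-theory of $K$ (the case
$m=n=1$) is decidable.}

\pf We may assume $G\neq0$. Factor $G$ in $K[t,x]$. If some irreducible factor
has degree one in $x$, then there is a solution for every $t$ that is not a
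root of its leading coefficient. The finitely many remaining $t$ can be tested
by factoring. If no factor has degree one in $x$, Hilbert's irreducibility
theorem gives a $t\in K$ for which no factor has a root in $K$, and the
sentence is false. \qed

\medskip

Our threefolds will first appear as solutions of two equations in five
unknowns. The next lemma removes one equation and one unknown. Devices of this
kind occur in \cite{MR} and \cite{DDF}.

\num{Lemma.}\label{hyp} \textsl{Let $c\in K^*$, $F\in K[x]$, and $H=H_0+yH_1$
with $H_0,H_1\in K[t,x,u]$. Put
$$U=(1-wH_1/2)^2+w^2(F-cY^2-H_0),\qquad H^\sharp=U^2-4w^2F.$$
Fix $t\in K$ and consider the system
\begin{equation}\label{sys}
y^2=F(x),\qquad X^2-cY^2=H(t,x,y,u).
\end{equation}}

\textsl{\textup{(i)} If $H^\sharp$ has a zero $(x,u,w,Y)\in K^4$, then
\eqref{sys} has a solution in $K$.}

\textsl{\textup{(ii)} If \eqref{sys} has a solution in $K$ with $H\neq0$, then
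$H^\sharp$ has a zero in $K^4$.}

\pf If $w\neq0$, $y^2=F(x)$ and $X=1/w-H_1/2-y$, then expanding gives
\begin{equation}\label{id}
w^2(X^2-cY^2-H)=U-2wy.
\end{equation}

(i) For $w=0$ we have $H^\sharp=1$, so $w\neq0$ at a zero. Put $y=U/(2w)$. Then
$y^2=F(x)$, and \eqref{id} provides $X$.

(ii) Keep $x,y,u$ fixed. The conic $X^2-cY^2=H$ is smooth and has a rational
point, so it has infinitely many. Choose one with $X+y+H_1/2\neq0$ and let $w$
be the inverse of this number. By \eqref{id} we have $U=2wy$, so $H^\sharp=0$.
\qed

\sect{Inert primitive divisors of elliptic divisibility sequences.}\label{eds}

\num{The curve.} Fix an elliptic curve $E:y^2=F(x)$ of rank one over $K$, with
$F\in\OO[x]$ a monic cubic. For $K=\Q$ one can take $F=x^3-2$. That every
number field has an elliptic curve of rank exactly one is a theorem of Koymans
and Pagano \cite{KP} and of Zywina (\cite{Zy}, Theorem 1.1). Let $P_0$ generate
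$E(K)$ modulo torsion.

Fix $k\in\N$ and distinct odd prime numbers $p_0,\dots,p_k$, and put
$N=p_0\cdots p_k$. Let $S$ consist of the archimedean places and the primes
dividing $6N\operatorname{disc}(F)$. Let
$$\phi(x)=\prod_{\pm T}\bigl(x-x(T)\bigr)\in K[x],$$
where $\pm T$ runs over the pairs of points of exact order $N$ in
$E(\overline K)$. This is the primitive part of the $N$-th division polynomial,
made monic.

\num{Lemma.}\label{red} \textsl{Let $\fq\notin S$ be a prime and let
$Q\in E(K)$ have infinite order.}

\textsl{\textup{(i)} The valuation $v_\fq(\phi(x(Q)))$ is positive if and only
if $Q$ has order $N$ modulo $\fq$. If it is negative, it is even.}

\textsl{\textup{(ii)} Let $\rho$ be the order of $Q$ modulo $\fq$, and let
$n\neq0$ be an integer. Then $nQ$ has order $N$ modulo $\fq$ if and only if
$v_{p_i}(\rho)=v_{p_i}(n)+1$ for all $i$ and $v_\ell(\rho)\le v_\ell(n)$ for
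all other prime numbers $\ell$.}

\pf (i) The curve has good reduction at $\fq$, and reduction at a prime above
$\fq$ maps $E[N]$ bijectively to the $N$-torsion of the reduced curve. In
particular the $x(T)$ are integral there. If $Q$ reduces to the origin, then
$v_\fq(x(Q))$ is negative and even, and so is
$v_\fq(\phi(x(Q)))=\deg(\phi)\,v_\fq(x(Q))$. Otherwise $x(Q)$ is integral, and
$\phi(x(Q))$ reduces to zero exactly when $Q$ reduces to one of the points
$\pm T$.

(ii) The order of $nQ$ is $\rho/\gcd(\rho,n)$. \qed

\num{Proposition (inertial Zsigmondy theorem on a grid).}\label{zsig}
\textsl{There are positive integers $e$ and $h$, with $e$ divisible by
$\#E(K)_{\rm tor}$, a prime $\fr\notin S$ and an element $c\in\OO$ such that the
following holds. Put
$$P=eP_0,\qquad \phi_n=\phi(x(nP))\quad(n\neq0),\qquad
n(\gamma)=\prod_{i=0}^k p_i^{h\gamma_i}\quad(\gamma\in\N^{k+1}).$$}

\textsl{\textup{(i)} We have $c\OO=\fr$, and $c$ is a square in $K_v$ for all
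$v\in S$.}

\textsl{\textup{(ii)} We have $v_\fr(\phi_n)\le0$ for all $n\neq0$.}

\textsl{\textup{(iii)} For every $\gamma\in\N^{k+1}$ there is a prime
$\fq_\gamma\notin S$, inert in $K(\sqrt c)$, modulo which $P$ has order exactly
$Nn(\gamma)$.}

\pf Choose a modulus supported on $S$ so large that every element congruent to
$1$ for this modulus is a square in $K_v$ for all $v\in S$. Let $K_1$ be its
ray class field. Every prime outside $S$ that splits completely in $K_1$ has a
generator as in (i). Pick one such prime $\fr_0$, and choose $j$ such that
$N^j$ kills the $p_i$-primary part of $E(\OO/\fr_0)$ for every $i$. The field
$K_2=K_1(E[N^{j+1}])$ is Galois over $K$ and unramified outside $S$. Let
$\sigma\in\mathrm{Gal}(K_2/K)$ be a Frobenius element at $\fr_0$.

Since $N$ is odd, $\phi(x)$ has simple zeros on $E$. So the double cover
$s^2=\phi(x)$ of $E$ is ramified and has genus at least two. By Faltings'
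theorem \cite{Fa} it has finitely many points over $K_2$. We can therefore
choose a positive multiple $e$ of $N^j\cdot\#E(K)_{\rm tor}$ such that
$\phi_1=\phi(x(eP_0))$ is not a square in $K_2$. Then
$$\mathrm{Gal}\bigl(K_2(\sqrt{\phi_1})/K\bigr)=\mathrm{Gal}(K_2/K)\times\Z/2.$$
By Chebotarev's theorem there is a prime $\fr\notin S$ whose Frobenius class in
$K_2$ is that of $\sigma$, and at which $\phi_1$ is a unit and a quadratic
non-residue. It splits completely in $K_1$, so it has a generator $c$ as in
(i).

The $N^{j+1}$-torsion subgroups of $E(\OO/\fr)$ and $E(\OO/\fr_0)$ are both
isomorphic to the group of fixed points of $\sigma$ on $E[N^{j+1}]$. Hence
$E(\OO/\fr)$ has no element of order $p_i^{j+1}$, and $N^j$ kills its
$p_i$-primary part for every $i$. As $N^j$ divides $e$, the order $\rho$ of $P$
modulo $\fr$ is prime to $N$. No multiple of $P$ has order $N$ modulo $\fr$, so
(ii) follows from \ref{red}(i).

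Choose $h\geq1$ with $p_i^h\equiv1\bmod\rho$ for all $i$, and let
$n=n(\gamma)$. Then $nP$ and $P$ have the same reduction modulo $\fr$. This
reduction is not the origin, because $\phi_1$ is a unit. So
$\phi_n\equiv\phi_1\bmod\fr$, and the Hilbert symbol $(c,\phi_n)_\fr$ equals
$-1$. By Hilbert reciprocity there is a second place $\fq$ with
$(c,\phi_n)_\fq=-1$. By (i), $\fq$ is not in $S$, and $c$ is a unit at $\fq$.
Therefore $c$ is a non-residue modulo $\fq$ and $v_\fq(\phi_n)$ is odd. By
\ref{red}(i), $nP$ has order $N$ modulo $\fq$. By \ref{red}(ii), $P$ has order
$Nn$. \qed

\medskip

We keep the notation of this proposition from now on. Note that $\phi_n\neq0$,
since $P$ has infinite order.

\sect{A diophantine parity predicate.}\label{par}

\num{The character $\Lambda$.} Let $L=K(\sqrt c)$. Up to \ref{exa} we only use
that $c$ generates a prime $\fr\nmid6$, and that $c$ is a square at the
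archimedean places and at the primes dividing $6$. Thus $\fr$ ramifies in $L$,
every other place is split or inert, and the residue field of an inert prime
has odd order at least $5$.

For $s\in K_v^*$ define $\hs{s}_v\in\Z/2$ by $(c,s)_v=(-1)^{\hs{s}_v}$. At a
split place this is zero. At an inert prime it is $v(s)\bmod2$. At $\fr$, a
unit $s$ has $\hs{s}_\fr=0$ exactly if it is a square modulo $\fr$. Also
$\hs{c}_\fr=0$ by reciprocity, since $\hs{c}_v=0$ at all other places.

For a non-split place $v$, put $L_v=K_v(\sqrt c)$ and define a homomorphism
$\lambda_v:L_v^*\to\Z/2$ as follows.
\begin{itemize}
\item If $v$ is inert, $\lambda_v(\theta)$ is the valuation of $\theta$ modulo
$2$. So $\lambda_v(\alpha+\beta\sqrt c)=\min(v(\alpha),v(\beta))\bmod 2$ for
$\alpha,\beta\in K_v$.
\item If $v=\fr$, write $\theta=(\sqrt c)^i\eta$ with $\eta$ a unit. Then
$\lambda_\fr(\theta)=0$ exactly if $\eta$ is a square in the residue field.
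\end{itemize}
For $\theta\in L^*$ let $\Lambda(\theta)=\sum_v\lambda_v(\theta)$, summed over
the non-split places. Almost all terms vanish, and $\Lambda:L^*\to\Z/2$ is a
homomorphism. Fix a quadratic non-residue $\alpha_0\in\OO$ modulo $\fr$ and put
$\theta_0=\alpha_0+\sqrt c$. Only $\fr$ contributes to $\Lambda(\theta_0)$, and
$$\Lambda(\theta_0)=1.$$

\num{Lemma.}\label{loc} \textsl{Let $v$ be non-split. Let $f,g\in K_v$, not both
zero, be such that $fg=X^2-cY^2$ for some $X,Y\in K_v$. Then
$\lambda_v(f+g\sqrt c)$ equals $\hs{f}_v$ if $f\neq0$, and equals $\hs{g}_v$ if
$g\neq0$.}

\pf We claim that $\lambda_v(f+g\sqrt c)$ is $\hs{f}_v$ when $v(f)\le v(g)$,
and $\hs{g}_v$ when $v(g)<v(f)$. This is clear at an inert prime. At $\fr$, the
element $f+g\sqrt c$ is a principal unit times $f$ in the first case, and a
principal unit times $g\sqrt c$ in the second. The claim follows because
$\lambda_\fr(\sqrt c)=0$, and because $\lambda_\fr$ and $\hs{\cdot}_\fr$ agree on
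$c$ and on the units of $K_\fr$. Finally, if $fg\neq0$, the hypothesis gives
$\hs{f}_v=\hs{g}_v$. \qed

\num{Ch\^atelet surfaces.}\label{cts} Let $R\in K[u]$ be separable of degree $3$
or $4$. Let $\overline V$ be a smooth projective compactification of the smooth
affine surface $X^2-cY^2=R(u)$. We need two known facts.

(a) The group $\Br\overline V$ is finite modulo constants. If $R=fg$ with $f$ and
$g$ irreducible quadratics, it is generated modulo constants by the quaternion
algebra $(c,f(u))$. See \cite{Sk}, Section 7.1.

(b) The set $\overline V(K)$ is dense in the set of adelic points orthogonal to
$\Br\overline V$. This is the theorem of Colliot-Th\'el\`ene, Sansuc and
Swinnerton-Dyer (\cite{CSS}, Theorem 8.11); see also \cite{CCS} for a product of
two quadratics.

By (a), the adelic set in (b) is open. So if it is non-empty, the affine surface
has a $K$-point with $R(u)\neq0$.

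\medskip

For $\theta=\alpha+\beta\sqrt c$ define $f_\theta$ and $g_\theta$ by
$\theta\,(u+\sqrt c)^2=f_\theta(u)+g_\theta(u)\sqrt c$, that is,
$$f_\theta=\alpha(u^2+c)+2c\beta u,\qquad g_\theta=\beta(u^2+c)+2\alpha u.$$

\num{Proposition.}\label{chat} \textsl{For every $\theta\in L^*$, the surface
$$V_\theta\ :\ X^2-cY^2=f_\theta(u)\,g_\theta(u)$$
has points over all completions of $K$. It has a $K$-point if and only if
$\Lambda(\theta)=0$. In that case it has a $K$-point with
$f_\theta(u)g_\theta(u)\neq0$.}

\pf Write $f=f_\theta$, $g=g_\theta$ and $\nu=\alpha^2-c\beta^2\neq0$. The
discriminants of $f$ and $g$, viewed as quadratics, are $-4c\nu$ and $4\nu$. A
common root would be a root of both $f+g\sqrt c$ and $f-g\sqrt c$, hence equal to
both $-\sqrt c$ and $\sqrt c$. So $fg$ is separable, of degree $3$ or $4$.

\textsl{Local points.} At a split place, $X^2-cY^2$ represents every element. At
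an inert prime, scale $\theta$ by an element of $K_v^*$ so that
$\min(v(\alpha),v(\beta))=0$. This changes $fg$ by a square. Now $f$ and $g$ have
non-zero reductions, with at most four roots in all. So $f(u)g(u)$ is a unit for
some integral $u$, and units are norms. At $\fr$, the terms $\alpha^2$ and
$c\beta^2$ have different valuations, so $\nu$ is a square or $-c$ times a square
in $K_\fr$. Then $g$ or $f$ has a root in $K_\fr$, which gives a point with
$X=Y=0$. As $V_\theta$ is smooth, there is at every place a local point with
$f(u)g(u)\neq0$.

\textsl{Proof of $\Rightarrow$.} Let $(X,Y,u)$ be a $K$-point. Let $s$ be one of
$f(u)$ and $g(u)$ that is not zero. Since $\Lambda$ kills squares, Lemma
\ref{loc} and reciprocity give
$$\Lambda(\theta)=\Lambda\bigl(f(u)+g(u)\sqrt c\bigr)=\sum_v\hs{s}_v=0.$$

\textsl{Proof of $\Leftarrow$.} By \ref{cts} it suffices to find an adelic point
orthogonal to the Brauer group. If $fg$ has a root in $K$, there is even a
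$K$-point. Otherwise $f$ and $g$ are irreducible quadratics. Take local points
$(X_v,Y_v,u_v)$ with $f(u_v)g(u_v)\neq0$. At a non-split place, Lemma \ref{loc}
gives
$$\hs{f(u_v)}_v=\lambda_v\bigl(\theta\,(u_v+\sqrt c)^2\bigr)=\lambda_v(\theta).$$
Hence $\sum_v\hs{f(u_v)}_v=\Lambda(\theta)=0$. So this adelic point is orthogonal
to $(c,f(u))$, and by \ref{cts}(a) to the whole Brauer group. \qed

\num{Example.}\label{exa} Take $K=\Q$ and $c=73$. If $\alpha$ and $\beta$ are
coprime integers with $73\nmid\alpha$, no inert prime contributes to
$\Lambda(\alpha+\beta\sqrt{73})$. So
$$X^2-73Y^2=\bigl(\alpha(u^2+73)+146\beta u\bigr)
\bigl(\beta(u^2+73)+2\alpha u\bigr)$$
has a rational solution exactly when $\alpha$ is a square modulo $73$.

\num{Definition.}\label{defb} We return to the data of \ref{zsig}. Note that no
inert prime lies in $S$. For $t\in K^*$ and an integer $n\neq0$, put
$$b_t(n)=\#\{\fq\text{ inert}\ :\ v_\fq(t)\text{ is odd and }
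0<v_\fq(t)<v_\fq(\phi_n^2)\}\bmod2.$$
Put $b_0(n)=0$. The comparison of valuations is the one in the divisibility
predicate of \cite{CZ}, 3.3. That predicate requires it at all inert primes of
odd order, whereas $b_t(n)$ counts the primes where it holds.

Let $\psi\in K(E)$ be the function $\phi(x)^2/(\phi(x)^2-c)$. It has no pole at a
point of $E(K)$, because $c$ is not a square. Put $\psi_n=\psi(nP)\in K^*$.

\num{Lemma.}\label{bit} \textsl{For all $t\in K$ and $n\neq0$,
$$b_t(n)=\Lambda(\psi_n+t\sqrt c)+\Lambda(1+t\sqrt c).$$}

\pf Let $v$ be inert. Since $c$ is a non-residue,
$v(\phi_n^2-c)=\min(v(\phi_n^2),0)$. Hence $v(\psi_n)=\max(v(\phi_n^2),0)$, which
is even and non-negative. The contribution of $v$ to the right hand side is
$$\min(v(\psi_n),v(t))+\min(0,v(t)).$$
This is even if $t=0$ or $v(t)\le0$. Otherwise it is odd exactly when $v(t)$ is
odd and smaller than $v(\phi_n^2)$.

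At $\fr$, the element $\psi_n-1=c/(\phi_n^2-c)$ has positive valuation by
\ref{zsig}(ii), and $1+t\sqrt c$ has valuation at most zero. So
$$\frac{\psi_n+t\sqrt c}{1+t\sqrt c}=1+\frac{\psi_n-1}{1+t\sqrt c}$$
is a principal unit, and $\fr$ contributes nothing. \qed

\medskip

The next lemma says that the elements of $K$ record exactly the finite subsets of
$\N^{k+1}$. For $n\neq0$ write $\mathbf v(n)=(v_{p_0}(n),\dots,v_{p_k}(n))$.

\num{Lemma.}\label{code} \textsl{\textup{(i)} For each $t\in K$, only finitely
many $\gamma\in\N^{k+1}$ satisfy $b_t(n(\gamma))=1$.}

\textsl{\textup{(ii)} For each finite set $C\subset\N^{k+1}$ there is a $t\in K$
such that, for all integers $n\neq0$,
$$b_t(n)=1\iff\mathbf v(n)\in hC.$$}

\textsl{\textup{(iii)} The function $b_t$ is periodic on the non-zero integers.
Its values and a period can be computed from $t$.}

\pf (i) Suppose $b_t(n(\gamma))=1$. Then $t\neq0$, and some inert prime $\fq$ has
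$v_\fq(t)>0$ and $v_\fq(\phi_{n(\gamma)})>0$. By \ref{red}, $P$ has order
$Nn(\gamma)$ modulo $\fq$. So $\fq$ determines $\gamma$, and there are finitely
many possible $\fq$.

(ii) The primes $\fq_\gamma$ of \ref{zsig}(iii) are distinct. By the Chinese
remainder theorem, the fractional ideal $\prod_{\gamma\in C}\fq_\gamma^{-1}$ has a
non-zero element of valuation exactly $-1$ at each of these primes. Let $t$ be its
inverse. Then $v_{\fq_\gamma}(t)=1$ for $\gamma\in C$, and $v_\fq(t)\le0$ at all
other primes. So $b_t(n)$ is the parity of the number of $\gamma\in C$ with
$v_{\fq_\gamma}(\phi_n)>0$. The order of $P$ modulo $\fq_\gamma$ is
$\prod p_i^{1+h\gamma_i}$. By \ref{red}, the condition
$v_{\fq_\gamma}(\phi_n)>0$ is therefore equivalent to $\mathbf v(n)=h\gamma$.
This holds for at most one $\gamma$.

(iii) We may assume $t\neq0$. Only the finitely many inert $\fq$ with
$d=v_\fq(t)>0$ matter. For these, the truth of $d<2v_\fq(\phi_n)$ depends only on
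the image of $nP$ in the finite group $E(\OO/\fq^d)$. The product of the orders of
these groups is a period, and all of this is computable. \qed

\sect{Recording computations.}

\num{Register machines.}\label{mach} Let $W\subseteq\N$ be recursively
enumerable. By \cite{Mi} there is a register machine that halts on input $a$ if
and only if $a\in W$. It has finitely many instructions, with distinct labels
$s\in\N$, each of one of two kinds:
\begin{itemize}
\item add $1$ to register $i$ and go to $s'$;
\item if register $i$ is positive, subtract $1$ from it and go to $s'$;
otherwise go to $s''$.
\end{itemize}
The machine halts when it reaches a label without an instruction. We number the
registers $2,\dots,k$. The machine starts at label $0$, with the input in register
$2$ and the other registers empty. We apply Sections \ref{eds} and \ref{par} with
this value of $k$.

A \textsl{configuration} is a vector $\gamma\in\N^{k+1}$. Its entry $\gamma_0$ is
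the current label, $\gamma_1$ is a clock, and the other entries are the registers.
Let $\eps_0,\dots,\eps_k$ be the standard basis, so that the initial configuration
is $a\eps_2$. To the instructions we attach \textsl{moves} $(\delta,\delta',I)$.
An instruction of the first kind gives the move
$$(s\eps_0,\ s'\eps_0+\eps_1+\eps_i,\ \{0\}),$$
and one of the second kind gives the two moves
$$(s\eps_0+\eps_i,\ s'\eps_0+\eps_1,\ \{0\}),\qquad
(s\eps_0,\ s''\eps_0+\eps_1,\ \{0,i\}).$$
For each move, and each $\mu\in\N^{k+1}$ whose entries indexed by $I$ vanish, draw
an edge from $\delta+\mu$ to $\delta'+\mu$. The edges are exactly the steps of the
machine, with the clock advancing by one. Let $C_a$ be the connected component of
$a\eps_2$ in the underlying undirected graph.

\num{Lemma.}\label{fin} \textsl{The set $C_a$ is finite if and only if $a\in W$.}

\pf If the machine does not halt, the clock takes infinitely many values on $C_a$.
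Suppose it halts in the configuration $\omega$. Every configuration has at most one
successor, and $\omega$ has none. So the set of configurations whose forward path
reaches $\omega$ is closed under edges in both directions, and it contains $C_a$.
Such a path has at most $\omega_1$ steps. Each configuration has at most one
predecessor for each move. Hence this set is finite. \qed

\num{Proposition.}\label{halt} \textsl{For a move $(\delta,\delta',I)$ put
$M_I=\prod_{i\in I}p_i$. A number $a\in\N$ lies in $W$ if and only if some
$t\in K$ satisfies both of the following conditions:}

\textsl{\textup{(A)} $b_t(n(a\eps_2))=1$;}

\textsl{\textup{(B)} $b_t(n(\delta)m)=b_t(n(\delta')m)$ for every move
$(\delta,\delta',I)$ and every integer $m$ prime to $M_I$.}

\pf Note that $M_I>1$, so $m\neq0$ in (B).

\textsl{Proof of $\Leftarrow$.} Take $m=n(\mu)$ in (B), with $\mu$ vanishing on
$I$. This shows that $b_t(n(\gamma))$ has the same value at both ends of every
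edge. By (A) it equals $1$ on all of $C_a$. So $C_a$ is finite by \ref{code}(i),
and $a\in W$ by \ref{fin}.

\textsl{Proof of $\Rightarrow$.} The set $C_a$ is finite. Choose $t$ for it as in
\ref{code}(ii). Then (A) holds. Let $m$ be prime to $M_I$. We have
$$\mathbf v(n(\delta)m)=h\delta+\mathbf v(m),\qquad
\mathbf v(n(\delta')m)=h\delta'+\mathbf v(m).$$
If $\mathbf v(m)\notin h\N^{k+1}$, both sides of (B) are zero. Otherwise
$\mathbf v(m)=h\mu$ with $\mu$ vanishing on $I$. Then $\delta+\mu$ and
$\delta'+\mu$ are joined by an edge, so both or neither lie in $C_a$. This gives
(B). \qed

\sect{Undecidability of the $\forall\exists^4$-theory.}

\num{Theorem.}\label{main} \textsl{Let $K$ be a number field and let
$W\subseteq\N$ be recursively enumerable. There are a polynomial
$G\in K[z,t,x_1,x_2,x_3,x_4]$ and a computable sequence $(z_a)_{a\in\N}$ in $K$
such that the equations
$$G(z_a,t,x_1,x_2,x_3,x_4)=0\qquad(a\in\N,\ t\in K)$$
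define hypersurfaces $\mathcal X_{a,t}\subset\A^4$ with the following properties.}

\textsl{\textup{(i)} We have $\mathcal X_{a,t}(K)\neq\emptyset$ for all $t\in K$
if and only if $a\notin W$.}

\textsl{\textup{(ii)} Every $\mathcal X_{a,t}$ has points over all completions of
$K$.}

\textsl{\textup{(iii)} There is an algorithm that decides, given $a$ and $t$,
whether $\mathcal X_{a,t}$ has a $K$-point.}

\pf We call the four unknowns $x,u,w,Y$. The polynomial $G$ will be a product of
factors that detect the failure of (A) or (B) in \ref{halt}.

\textsl{Failure of \textup{(A)}.} Put $z_a=\psi_{n(a\eps_2)}$. This is computable
from $a$. With $\theta=(z+t\sqrt c)(1+t\sqrt c)$, let
$$G_0=w^2-cY^2-f_\theta(u)g_\theta(u)\ \in K[z,t,u,w,Y].$$
For $z=z_a$ and $t\in K$ we have $\theta\neq0$, and
$\Lambda(\theta)=b_t(n(a\eps_2))$ by \ref{bit}. By \ref{chat}, $G_0$ then has
zeros over all completions, and it has a zero over $K$ exactly if (A) fails.

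\textsl{Failure of \textup{(B)}.} Fix a move $(\delta,\delta',I)$, write $M=M_I$,
and fix an integer $j$ prime to $M$ with $0<j<M$. Consider the morphism
$$\tau:E\to E,\qquad Q\mapsto MeQ-jP.$$
A point $Q\in E(K)$ is $lP_0$ plus a torsion point, for some $l\in\Z$. Then
$\tau(Q)=mP$ with $m=Ml-j$. (This is where we use that the rank is one.) As $Q$
runs over the affine $K$-points of $E$, the integer $m$ stays in the class of $-j$
modulo $M$, and it takes all positive values in that class.

The functions $Q\mapsto\psi(n(\delta)\tau(Q))$ and
$Q\mapsto\psi(n(\delta')\tau(Q))$ have no poles in $E(K)$. Let $D\in K[x]$ be a
high power of the product of the minimal polynomials of the abscissas of their
affine poles. The two functions can then be written as $R(x,y)/D(x)$ and
$R'(x,y)/D(x)$ with $R,R'\in K[x,y]$. Moreover, $D$ does not vanish at any affine
$K$-point $Q$, since the only points with the same abscissa are $\pm Q$. Put
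$$\Theta=\theta_0\,(R+tD\sqrt c)\,(R'+tD\sqrt c)\ \in L[t,x,y].$$
At $t\in K$ and an affine $K$-point $Q$, it takes the non-zero value
$$\Theta(t,Q)=D(x(Q))^2\,\theta_0\,\bigl(\psi_{n(\delta)m}+t\sqrt c\bigr)
\bigl(\psi_{n(\delta')m}+t\sqrt c\bigr).$$
Since $\Lambda(\theta_0)=1$, Lemma \ref{bit} gives
\begin{equation}\label{viol}
\Lambda(\Theta(t,Q))=1+b_t(n(\delta)m)+b_t(n(\delta')m).
\end{equation}

Let $H=H_0+yH_1$ be the remainder of $f_\Theta(u)g_\Theta(u)\in K[t,x,y,u]$ modulo
$y^2-F(x)$, and form $H^\sharp$ as in \ref{hyp}. A solution of the system
\eqref{sys} is an affine point $Q\in E(K)$ together with a $K$-point of
$V_{\Theta(t,Q)}$. By \ref{chat}, if there is a solution, there is one with
$H\neq0$. So \ref{hyp}, \ref{chat} and \eqref{viol} show that $H^\sharp$ has a zero
in $K^4$ exactly if $b_t(n(\delta)m)\neq b_t(n(\delta')m)$ for some $m$ coming from
an affine $K$-point. By the periodicity in \ref{code}(iii), this happens exactly if
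the inequality holds for some $m\equiv-j\bmod M$.

\textsl{Conclusion.} Let $G$ be the product of $G_0$ and the finitely many
polynomials $H^\sharp$, taken over all moves and all $j$. After substituting
$z=z_a$ and $t\in K$, the factor $G_0$ is non-constant and each $H^\sharp$ equals
$1$ at $w=0$. So $\mathcal X_{a,t}$ is a hypersurface. We have shown that
$$\mathcal X_{a,t}(K)=\emptyset\iff t\text{ satisfies (A) and (B)}.$$
Now (i) is Proposition \ref{halt}, and (ii) holds because of the factor $G_0$. By
\ref{code}(iii), conditions (A) and (B) can be checked by a finite computation,
which proves (iii). \qed

\num{Corollary.}\label{cor} \textsl{For every number field $K$, the
$\forall\exists^4$-theory of $K$ is undecidable, even for polynomials of bounded
degree. In particular, no algorithm decides, for $G\in\Z[t,x_1,x_2,x_3,x_4]$,
whether
$$(\forall t\in\Q)(\exists x_1,x_2,x_3,x_4\in\Q)\ :\ G(t,x_1,x_2,x_3,x_4)=0.$$
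Nor does any algorithm decide whether a one-parameter family of hypersurfaces in
$\A^4$ over $K$ contains a counterexample to the Hasse principle.}

\pf Apply \ref{main}(i) and (ii) to a recursively enumerable set $W$ that is not
recursive. \qed

\sect{Discussion of the bound.}\label{disc}

\num{Where the difficulty lies.} Let $W$ be non-recursive. For $a\in W$, consider
the least height of a $t$ with $\mathcal X_{a,t}(K)=\emptyset$. This height is not
bounded by any computable function of $a$. Otherwise \ref{main}(iii), applied to
the finitely many $t$ below the bound, would decide $W$. So the undecidability comes
entirely from the search over the parameter. Theorem \ref{main} says nothing about
Hilbert's Tenth Problem in four unknowns.

For $K=\Q$, the element $t$ in \ref{code}(ii) can be taken to be the product of the
primes $\fq_\gamma$. Corollary \ref{cor} therefore remains true if $t$ ranges only
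over the positive squarefree integers.

\num{Curves and surfaces.} One would like to know the least $n$ for which the
$\forall\exists^n$-theory of $K$ is undecidable. Lemma \ref{one} and Corollary
\ref{cor} give $2\le n\le4$, and we have not been able to close this gap. An
algorithm for $n=2$ would in particular decide whether a plane curve has a rational
point.

To reach $n=3$ by the present method, one could replace $u$ by a function on $E$.
Our threefolds would become conic bundles over $E$, and the fibres without rational
points would still have none. But the implication $\Leftarrow$ of \ref{chat} needs
the free variable $u$. Without it, one would have to show that certain functions on
$E$ take a value that is a norm from $L$ at some multiple of $P$ with index in a
prescribed residue class. We do not know how to do this, nor whether it is true.

\renewcommand{\refname}{\normalsize References}
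\end{document}
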